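\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\mass}{mass}

\begin{document}

\title{The master $T$-operator for the Heisenberg magnet\\ and the failure of KPZ scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spin correlations in integrable isotropic magnets at infinite temperature have been conjectured to follow the stationary Kardar--Parisi--Zhang (KPZ) scaling function. We disprove this for the classical $SU(2)$ Heisenberg magnet in the discrete-time form of Krajnik and Prosen. Its scaling function exists and is entire. Along the imaginary axis it lacks a term which the KPZ function possesses. The proof combines a Gaudin limit of the Lax matrices with a Hirota equation for their averages.
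\end{abstract}

\noindent Keywords: Heisenberg magnet, Gaudin model, master $T$-operator, Hirota equation, superdiffusion, KPZ scaling function

\section{Introduction}

This paper concerns the relations among three objects:
\begin{itemize}
\item[(i)] The Gaudin model and its master $T$-operator,
\item[(ii)] Spin transport in the isotropic Heisenberg magnet at infinite temperature,
\item[(iii)] The stationary KPZ scaling function of Pr\"ahofer and Spohn \cite{PS}.
\end{itemize}
The link (ii)--(iii) was found numerically, in the quantum chain \cite{LZP} and in classical integrable magnets \cite{Das,KP}. It was conjectured for all integrable chains with non-abelian symmetry \cite{Ye}. Higher cumulants of the spin transfer do not follow KPZ, but precise simulations support the conjecture for the two-point function \cite{Tak}. For the quantum chain the exponent $3/2$ has recently been derived microscopically; see \cite{Takasan} and the manuscripts discussed there. Both \cite{Takasan} and \cite{KUD} list the identification of the scaling function as open.

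The master $T$-operator of the Gaudin model was constructed by Alexandrov, Leurent, Tsuboi and Zabrodin \cite{ALTZ}. They proved that it obeys Hirota equations and asked for physical consequences of the resulting quantum-classical correspondence. We develop a link (i)--(ii) and use it to decide (ii)--(iii), negatively, for the classical magnet.

The argument has four parts.
\begin{itemize}
\item The scaling limit of the magnet reduces to a Gaudin limit. There a shift of the spectral parameter acts as a Galilean boost, so the scaling function is entire.
\item Lax matrices averaged over one spin commute and obey a Hirota equation.
\item This equation bounds the large deviations of Lyapunov exponents in time-like directions.
\item The bound justifies a random deformation of a contour, which gives the scaling function along the imaginary axis.
\end{itemize}
The two sides correspond as follows.
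\begin{center}
\begin{tabular}{ccc}
\bf Gaudin & & \bf Heisenberg magnet\\[4pt]
\it master $T$-operator & $\longleftrightarrow$ & \it averaged Lax matrix\\
\it Hirota equation & $\longleftrightarrow$ & \it large deviation rate\\
\it quadratic Hamiltonians & $\longleftrightarrow$ & \it variance of the spin transfer\\
\it spectral parameter & $\longleftrightarrow$ & \it rescaled position
\end{tabular}
\end{center}

We now state the result precisely. Fix $\tau>0$ and place independent uniform unit vectors of $\mathbb R^3$ on the sites of $\mathbb Z$. Each time step acts on pairs $S,S'$ of neighbours, alternately on even and odd bonds. It rotates both spins about $S+S'$ by the angle $2\arctan(2\tau/|S+S'|)$. This is the magnet of \cite{KP}. Let $h(x,t)\in\mathbb R^3$, for $x+t$ even, be the height function: $h(0,0)=0$, and its increments in $x$ are the spins at time $t$. Put
$$V(x,t)=\tfrac13\E|h(x,t)|^2 .$$
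Half the second difference of $V$ in $x$ is the spin correlation function. Let $g_{\rm KPZ}$ be the function of \cite{PS}, recalled in section \ref{sec:kpz}.

\begin{theorem}\label{main}
{\rm(a)} Let $s=(4\tau t)^{1/3}$. The limit $g(x)=\lim s^{-2}V(x_t,t)$, as $t\to\infty$ with $x_t/s^2\to x$, exists and does not depend on $\tau$. It extends to an entire function with $|g(x)|\le Ce^{C|x|^3}$.

{\rm(b)} With $p=3.005$, as $W\to\infty$,
\begin{equation}\label{law}
\int_0^\infty\Bigl(g(iy)+\frac4{27}\,y^4\Bigr)e^{-(y/W)^p}dy=O(W^{2.95}).
\end{equation}

{\rm(c)} There are no constants $A$ and $B>0$ such that $g''(x)=A\,g_{\rm KPZ}''(x/B)$.
\end{theorem}
By (a), the rescaled correlation function converges to $g''$ as a distribution. Thus (c) disproves the conjecture for this magnet, for every $\tau$. The reason is that $g_{\rm KPZ}(iy)$ contains a term $y^2$, which (\ref{law}) excludes. We do not treat the quantum chain.

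Some ingredients have clear antecedents. The rate function in section \ref{sec:ld} is a Yang--Yang entropy of the kind used for soliton gases in \cite{DGIV,BKI} and in ballistic fluctuation theory \cite{BMFT}. The averaged Lax matrices resemble the Hecke operators of \cite{EFK}. Appendix A follows the compactness method of elliptic regularity theory. No hydrodynamic hypothesis is assumed.

\section{The magnet as a lattice of Lax matrices}

\subsection{Lines and vertices}

Identify $\mathbb R^3$ with $su(2)$ so that $\det S=|S|^2$. A \emph{line} is a number $w=z+i\ell$ with $\ell>0$. For a unit vector $S$ put $q=z+\ell S$ and
$$L_w(\lambda)=\frac{1+\lambda q}{\sqrt{(1+\lambda w)(1+\lambda\bar w)}},\qquad\lambda=\xi+iy .$$
This matrix has determinant $1$ and is unitary for real $\lambda$. The exchange relation
$$(1+\lambda q_2)(1+\lambda q_1)=(1+\lambda q_1')(1+\lambda q_2')$$
is solved by conjugating $q_1,q_2$ with $q_2-\bar q_1$, where $\bar q=z-\ell S$. This rotates both spins about $\ell_1S_1+\ell_2S_2$ by an angle depending only on $S_1\cdot S_2$. Hence it preserves the uniform measure.

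A product of factors $1+\lambda q$ with independent uniform spins almost surely has no scalar divisor. It then has a unique factorization for each order of its lines: the right factor is determined by the remainder modulo $(1+\lambda w)(1+\lambda\bar w)$.

We therefore obtain a lattice whose vertices are the finite integer combinations $\nu=\sum\nu(w)[w]$ of any countable set of lines. Its edges carry matrices $L_w$. The transport $\Psi(\nu,\nu')$ from $\nu$ to $\nu'$ is independent of the path, and its law depends only on $\nu'-\nu$. \emph{Along an increasing path the spins are independent and uniform.} Put
$$\Psi_\mu=\Psi(0,\mu),\qquad h(\mu)=\Psi_\mu'(0),\qquad V(\mu)=\tfrac13\E|h(\mu)|^2,\qquad\mass\mu=\sum|\mu(w)|\ell^2 .$$
Then $V(\mu)\le\mass\mu$. The magnet consists of the vertices $n_+[\tau+i]+n_-[-\tau+i]$, with $x=n_++n_-$ and $t=n_--n_+$.

\subsection{Weyl vectors}

For a unit vector $n\in\mathbb C^2$, the quantity $\|L_wn\|^2$ is uniform on $[e^{-2r},e^{2r}]$, where $e^{-2r}=|1+\lambda w|/|1+\lambda\bar w|$. Thus
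$$\gamma_w(\lambda):=\E\log\|L_wn\|=r\coth2r-\tfrac12,\qquad y^2\Delta\gamma_w=2\gamma_w .$$
For non-real $\lambda$, define directions in $\mathbb{CP}^1$ by
$$n_\pm(\nu)=\lim_{k\to\infty}\Psi(\nu\mp k[w],\nu)v,$$
with $v$ independent and uniform. The limits exist by Furstenberg's contraction theorem \cite{Fur}, and do not depend on $v$.

Moving one more edge through the $k$ edges shows that $\Psi(\nu,\nu')n_\pm(\nu)=n_\pm(\nu')$. This also holds for a factor $1+\lambda q$ of rank one. It follows that $n_\pm$ do not depend on $w$. Each $n_\pm(\nu)$ is uniform. For $\nu\le\nu'$, the function $n_+(\nu)$, the spins between $\nu$ and $\nu'$, and the function $n_-(\nu')$ are independent.

Using unit representatives, put
$$U=\log\|\Psi\|,\quad\phi_\pm=\log\|\Psi n_\pm(\nu)\|,\quad\phi=\tfrac12(\phi_+-\phi_-),\quad\alpha(\nu)=-\log|n_+(\nu)\wedge n_-(\nu)|,$$
where $\Psi=\Psi(\nu,\nu')$. The $\phi_\pm$ are additive along paths, and $\phi_++\phi_-=\alpha(\nu')-\alpha(\nu)$. Also $\E e^{\alpha}=2$. Expanding a vector in the basis $n_\pm$ gives
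\begin{equation}\label{Uphi}
0\le U-|\phi|\le2\alpha(\nu)+2\alpha(\nu')+1 .
\end{equation}
Along an increasing path the increments of $\phi_+$ are independent and bounded by $|r|$. Let $\mu=\nu'-\nu$, and assume $|\lambda w|\le\frac12$ on its support. Hoeffding's inequality gives, for the $L^q$ norms with $q\ge1$,
\begin{equation}\label{hoef}
\E\phi=\bar\phi_\mu:=\sum\mu(w)\gamma_w,\qquad\|\phi-\bar\phi_\mu\|_q\le C\bigl(|y|\sqrt{q\mass\mu}+q\bigr).
\end{equation}

\begin{lemma}\label{angles}
Let $D$ be a disc in the upper half-plane and $n_*(\lambda)$ a direction field independent of $n_+(\nu)$. For every integer $k\ge1$,
$$\E\exp\bigl(-k\avg_D\log|n_+\wedge n_*|\bigr)\le2^k\exp\Bigl(k^2\avg_{D\times D}\log\Bigl|\frac{\lambda-\bar\lambda'}{\lambda-\lambda'}\Bigr|\Bigr).$$
\end{lemma}

\noindent{\it Proof.} Fix $\lambda_1,\dots,\lambda_k\in D$ and approach $\nu$ along the lines $-1/\lambda_j$. Then $n_+(\lambda_j)$ is the image of $(1+\lambda_jq_1)\cdots(1+\lambda_jq_j)$. Given $q_1,\dots,q_{j-1}$, it is a uniform direction moved by a matrix of condition number at most $\prod_{i<j}|\lambda_j-\bar\lambda_i|/|\lambda_j-\lambda_i|$. So the joint density of the $n_+(\lambda_j)$ is at most $J=\prod_{i<j}|\lambda_j-\bar\lambda_i|^2/|\lambda_j-\lambda_i|^2$. Hence $\E J^{-1}\prod_j|n_+\wedge n_*|^{-1}(\lambda_j)\le2^k$. Average over $D^k$ and use Jensen's inequality. Q.E.D.

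\section{The Gaudin limit and the scaling function}

\subsection{Reduction to short spins}

The function $U$ is subharmonic, symmetric under conjugation, and zero on the real axis. Put $N_\mu(\rho)=\max_{|\lambda|\le\rho}\log\|\Psi_\mu\|$. Harmonic measure in a half-disc and the submean property give
\begin{equation}\label{harm}
U(\lambda)\le C|y|\,N(\rho)/\rho\quad(|\lambda|\le\rho/2),\qquad N(\rho)\le4\avg_{|\lambda|\le2\rho}U .
\end{equation}
The linear decay in the first bound improves to almost quadratic decay.

\begin{lemma}\label{improve}
If $\Psi_\sigma$ is holomorphic near $|\lambda|\le\rho_1$, then for $\rho\le\rho_1$
$$\|N_\sigma(\rho)\|_q\le C\bigl((\rho/\rho_1)^{19/10}\|N_\sigma(\rho_1)\|_q+q\bigr),$$
with an absolute constant $C$.
\end{lemma}
The proof is in Appendix A.

Define moments
$$m_0=\sum\mu(w)\ell^2,\qquad m_1=\sum\mu(w)\ell^2z,\qquad m_2=\sum\mu(w)\ell^2(z^2-\ell^2/5).$$
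If $\mu$ is supported in $|w|\le1/R$ and $|\lambda|\le R/2$, Taylor expansion gives
\begin{equation}\label{taylor}
\bar\phi_\mu=\tfrac23y^2\bigl[m_0-4m_1\xi+2m_2(5\xi^2-y^2)+O(|\lambda|^3R^{-3}\mass\mu)\bigr].
\end{equation}
Say that $\mu$ has \emph{scale $s$} if it is supported in $|w|\le C/s$, $\mass\mu\le Cs$, and $|m_0|,|m_1|\le C$.

For $1\le R\le cs$, choose $\nu_R$ on three lines with $z=0,\pm1/(2R)$ and very small $\ell$, whose three moments agree with those of $\mu$ within $R^{-4}$. Then $\mass\nu_R\le CR$. This is the Gaudin limit, with $\ell$ in the role of the parameter $\eta$ of \cite{ALTZ}.

\begin{prop}\label{rigid}
Let $\mu$ have scale $s$, and let $1\le\rho\le R/4$. Put $B=R^{-2}\rho^5+R^{-1/16}\rho^{19/10}q^{31/80}$. Then
\begin{equation}\label{rem}
\|N_{\mu-\nu_R}(\rho)\|_q\le C\bigl(B+B^{1/5}q^{4/5}+q\rho/R\bigr).
\end{equation}
Consequently $\E e^{qN_\mu(\rho)}\le e^{C_q\rho^3}$ for $1\le\rho\le c_qs$. For $|\lambda|\le\rho$ and $1\le\rho\le cs^{5/8}$,
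\begin{equation}\label{conc}
\|\phi(0,\mu)-\bar\phi_\mu\|_q\le C(\rho^{9/5}q^{2/5}+q).
\end{equation}
\end{prop}

\noindent{\it Proof.} Telescope over dyadic scales. It suffices to treat one term $\sigma$, with support in $|w|\le1/R$, mass at most $CR$, and moments $O(R^{-4})$. By (\ref{Uphi}), (\ref{hoef}), (\ref{harm}) and (\ref{taylor}),
$$\|N_\sigma(\rho_1)\|_q\le C(R^{-2}\rho_1^5+\rho_1\sqrt{qR}+q),\qquad1\le\rho_1\le R/4 .$$
For $q\ge cR^3$ this is $O(q)$. Otherwise use Lemma \ref{improve} with $\rho_1=\max(\rho,q^{1/8}R^{5/8})$. In both cases $\|N_\sigma(\rho)\|_q\le C(B+q)$.

If $B<q$, apply this at the largest radius $\rho_2\le R/4$ for which $B\le q$, and then use (\ref{harm}). Either $\rho_2=R/4$ or $(\rho/\rho_2)^5\le B/q$. This proves (\ref{rem}) for $\sigma$, and the bound is summable over dyadic $R$.

Taking $R=4\rho$ gives $\|N_\mu(\rho)\|_q\le C(\rho^3+q)$, so some exponential moment is bounded. Enlarging the radius by a constant factor in (\ref{harm}) gives every exponential moment. For (\ref{conc}), take $R=\max(4\rho,\rho^{8/5}q^{-1/5})$ and apply (\ref{hoef}) to $\nu_R$. Q.E.D.

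\subsection{The Galilean symmetry}

Let $\mu_s$ have scale $s\to\infty$, with $m_0\to x$ and $m_1\to-\frac14$. By (\ref{rem}) and Cauchy's estimate, $\|h(\mu_s)-h(\nu_R)\|_2\to0$ as $R\to\infty$, uniformly in $s$. For two such sequences and fixed $R$, the $\nu_R$ can be chosen to differ by a vertex of mass $O(R^{-2})+o(1)$. Hence $V(\mu_s)$ has a limit $g(x)$ which is independent of the sequence. Dividing the lines of the magnet by $s=(4\tau t)^{1/3}$ gives such a sequence.

Consider
$$\cH(\lambda)=\det\Psi_\mu'=-\tfrac12\operatorname{tr}\bigl(\Psi_\mu'\Psi_\mu^{-1}\bigr)^2 .$$
It generates the quadratic Hamiltonians of the classical Gaudin model with Lax matrix $\Psi_\mu'\Psi_\mu^{-1}$.

For real $c$, the matrices $\Psi_\nu(c)^{-1}\Psi_\nu(c+\lambda)$ form a lattice with lines $w/(1+cw)$. Along an increasing path, each spin is rotated by a function of the preceding spins, so the spins remain independent and uniform. The new vertex $\mu^c$ has $\bar\phi_{\mu^c}(\lambda)=\bar\phi_\mu(\lambda+c)$ and $3V(\mu^c)=\E\cH(c)$. For $x=0$ this gives
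\begin{equation}\label{gal}
\E\cH(c)\longrightarrow3g(c).
\end{equation}
By Proposition \ref{rigid}, $\E|\cH(\lambda)|\le Ce^{C|\lambda|^3}$ for $|\lambda|\le cs$. Vitali's theorem extends (\ref{gal}) to the complex plane and proves Theorem \ref{main}(a).

\subsection{Regularity on small discs}

From now on $\mu=\nu_R$, with moments $(0,-\frac14,0)$, and $R$ is as large as required. Thus, up to a negligible error,
$$\bar\phi=\tfrac23y^2\xi .$$
Fix a small $\epsilon>0$. With a smooth radial probability density $\omega$ on the unit disc, put
$$\tilde\phi(\lambda)=\int\phi\bigl(\lambda+\lambda^{-2-6\epsilon}\zeta\bigr)\,\omega(\zeta)\,d^2\zeta,\qquad Q=(2\p\tilde\phi)^2 .$$
We cut $\tilde\phi$ off smoothly for $|\lambda|\le10$.

At scale $\rho$ we use the variable $u=\lambda/\rho$, in a compact subset of the upper half-plane. All derivatives, including those in $\cH$ and $Q$, are then taken in $u$. Put $M=\rho^3$ and $\delta=M^{-1-2\epsilon}$. Write $X\prec B$ if $\|X\|_q\le C_qM^{C\epsilon}B$ for all $q$, where the $C$ in the exponent is absolute.

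\begin{lemma}\label{reg}
{\rm(a)} There is $\mathcal E(u)$ with $\E e^{q\mathcal E}\le M^{C_q}$ for all $q$, such that
$$U\le|\tilde\phi(u)|+\mathcal E(u),\qquad|\tilde\phi-\tilde\phi(u)|\le\mathcal E(u)\qquad\text{on }D(u,\delta).$$
Also $\nabla\tilde\phi\prec M$.

{\rm(b)} $\E|\nabla\tilde\phi-\nabla\bar\phi|^2\le M^{6/5+C\epsilon}$.

{\rm(c)} If $|\operatorname{Re}u|\le M^{-3/10}$, then $\E|\Delta\tilde\phi|\le M^{7/10+C\epsilon}$ and
$$|\cH+Q|\,1_{\{|\tilde\phi|\le1\}}\le M^{13/10+C\epsilon}+Z,\qquad\text{where }Z\ge0,\quad\E Z\le M^{7/10+C\epsilon}.$$
\end{lemma}
The proof is in Appendix B.

\section{The master $T$-operator and large deviations}\label{sec:ld}

\subsection{The Hirota equation}

Fix points $\lambda_j$ in the upper half-plane and real numbers $k_j$ with $|k_j|<1$. On continuous functions of directions $n_j$ define
$$(\mathsf T_wf)(n_1,n_2,\dots)=\E\prod_j\|L_w(\lambda_j)n_j\|^{k_j}\,f\bigl(L_w(\lambda_1)n_1,L_w(\lambda_2)n_2,\dots\bigr).$$
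These operators play the role of the master $T$-operator, with marked points $\lambda_j$. They commute by the exchange relation, and they commute with rotations.

A commuting family of operators on $C(X)$, $X$ compact, which preserve strict positivity has a common eigenmeasure \cite{KR}. Let $m$ be a rotation-invariant probability eigenmeasure, and let $\beta(w)$ be the eigenvalues. Since $0\le U-\int\log\|\Psi n\|dn\le\frac12$, Jensen's inequality gives
\begin{equation}\label{beta}
\E\exp\sum_jk_j\log\|\Psi_{n[w]}(\lambda_j)\|\le e^{\sum|k_j|}\beta(w)^n\qquad(n\ge1).
\end{equation}

\begin{lemma}\label{hirota}
Away from the points $-1/\lambda_j$, the function $\mathcal B=\ell\beta$ satisfies
$$\mathcal B\,\Delta\mathcal B-|\nabla\mathcal B|^2=-1 .$$
\end{lemma}

\noindent{\it Proof.} Take the lines $w\pm\zeta$, with imaginary parts $\ell_1,\ell_2$. We have $\beta(w+\zeta)\beta(w-\zeta)=\E\mathcal F(P)$, where $P=(1+\lambda q_1)(1+\lambda q_2)$. The function $\mathcal F$ is smooth, rotation invariant, and equal to $1$ on scalar polynomials.

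The rotation invariants of $P$ are polynomials in $A=|\ell_1S_1+\ell_2S_2|^2$ and the coefficients of $\det P$. For fixed $w$, the latter depend only on $\zeta^2$. By Schwarz's theorem on smooth invariants \cite{Sch}, $\mathcal F$ is a smooth function of $A$ and $\zeta^2$.

The variable $A$ is uniform on $[4(\operatorname{Im}\zeta)^2,4\ell^2]$, an interval of length $4\ell_1\ell_2$. Therefore
$$\mathcal B(w+\zeta)\mathcal B(w-\zeta)=\frac14\int_{4(\operatorname{Im}\zeta)^2}^{4\ell^2}\mathcal F(A,\zeta^2)\,dA .$$
Apply the Laplacian in $\zeta$ at $\zeta=0$. The right side gives $-2\mathcal F(0,0)=-2$. Q.E.D.

Write $\Delta_h=y^2\Delta$ and $dA=d\xi\,dy/y^2$.

\begin{prop}\label{yy}
Let $\varepsilon$ be smooth with compact support in the upper half-plane, and let $-1/w$ lie outside this support. With $U=\log\|\Psi_{n[w]}\|$,
$$\E\exp\frac1{2\pi}\int U\bigl[\Delta_h\varepsilon-2(e^\varepsilon-1)\bigr]dA\le e^{o(n)}\qquad(n\to\infty).$$
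\end{prop}

\noindent{\it Proof.} Let $\sigma=\frac1{2\pi}[\Delta_h\varepsilon-2(e^\varepsilon-1)]dA$. It is the average of its Riemann sums $\sigma_1=\sum k_j\delta_{\lambda_j}$ over all translates of a fine grid. By Jensen's inequality and (\ref{beta}), it suffices to show that $\beta(w)\to1$, uniformly in the translate, as the mesh tends to zero.

Put $\varepsilon_1(\lambda)=-2\log\beta(-1/\lambda)$. It vanishes at the boundary of the half-plane and equals $k_j\log|\lambda-\lambda_j|+O(1)$ near $\lambda_j$. Lemma \ref{hirota} becomes
$$\Delta\varepsilon_1=2y^{-2}(e^{\varepsilon_1}-1)+2\pi\sigma_1 .$$
Let $P$ solve $\Delta P=2\pi(\sigma_1-\sigma)$ with zero boundary values. Then $d=\varepsilon_1-\varepsilon-P$ is bounded, vanishes at the boundary, and satisfies $\Delta_hd=2e^\varepsilon(e^{d+P}-1)$. By the maximum principle, $|d|$ is at most the Green potential of $C|e^P-1|\,dA$.

As the mesh shrinks, $e^P-1\to0$ in $L^1_{\rm loc}$. Away from the support, $|P|\le o(1)\,y/|\lambda+i|^2$. So $d$ and $P$ tend to zero at $-1/w$. Q.E.D.

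\subsection{Time-like large deviations}

For $a\ge0$ put
$$\mathfrak H(a,b)=\sup_{\varepsilon\in\mathbb R}\,[\varepsilon b-2(e^\varepsilon-1)a],\qquad I(F)=\frac1{2\pi}\int\mathfrak H\bigl(|F|,\operatorname{sgn}F\cdot\Delta_hF\bigr)dA .$$

\begin{lemma}\label{var}
Let $\bar F=y^2(\xi-x_0)$ with $0.572\le x_0\le0.575$. Let $F$ be continuous, with $\Delta F$ locally in $L\log L$ and $|F|\le Cy$ on bounded sets. Assume $\int_{r<|u|<2r}|F-\bar F|\,d^2u=o(r^4)$ along dyadic $r$. Then $I(F)\ge2F(i)+0.002$.
\end{lemma}
The proof is in Appendix C. It matters that $0.575<\tan(\pi/6)$.

\begin{prop}\label{ld}
For $u$ in a compact part of the sector $-0.575\,y\le\xi\le-0.572\,y$, there is $c>0$ such that, for large $\rho$,
$$\E\bigl[e^{(2+c)\tilde\phi(u)}1_{\{\tilde\phi(u)\ge-1\}}\bigr]\le e^{-cM}.$$
The symmetric statement holds for $-\tilde\phi$ in the reflected sector.
\end{prop}

\noindent{\it Proof.} By (\ref{conc}), $\PP(\tilde\phi\ge-1)\le e^{-cM}$. Also $\E e^{4\tilde\phi}\le e^{CM}$. It therefore suffices to prove the following. Suppose $u_\rho\to u_0$, $a>0$, and the events $\{\tilde\phi(u_\rho)\ge aM\}$ have probability at least $e^{-I_0M}$. Then $I_0\ge2a+c_1$, for a fixed $c_1>0$.

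Condition on these events. We repeatedly use Markov's inequality in this form: if $\E e^{MY}\le e^{o(M)}$, then every conditional limit of $Y$ is at most $I_0$.

{\it Limits.} Fix a compact set $K$ and a line $w=ic/\rho$ whose singularity lies outside a neighbourhood of $K$. For rational $x$, let $x$ also denote the vertex $\lfloor xM\rfloor[w]$. The functions $U/M$ between the vertices $x$ and $\mu$ are subharmonic and locally bounded in probability. They converge in law in $L^1_{\rm loc}$ along a subsequence. Use a diagonal subsequence for an exhaustion by sets $K$, and fix a typical realization of the limit.

By Lemma \ref{angles}, all angle terms divided by $M$ tend to zero in $L^1(K)$. For $x<x'$ the same holds for $U-\phi_+$; take for $n_*$ the most contracted direction. So $\phi(0,x)/M\to F_x$, and $F_{x'}-F_x$ is nonnegative and subharmonic. Hoeffding's inequality for averages over small discs gives
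\begin{equation}\label{holder}
|F_{x'}-F_x-(x'-x)\gamma_w|\le C\sqrt{x'-x}\quad\text{on }K .
\end{equation}
Taking $x$ very negative in (\ref{Uphi}) for the pair $x,\mu$ shows that $\phi(0,\mu)/M$ also has a limit $F$. Every $|F-F_x|$ is subharmonic.

By (\ref{harm}), $|F|\le Cy$ on bounded sets. By (\ref{conc}) with $q=M$, the conditional mean of $|F-\frac23y^2\xi|$ is $O(1+|u|^{9/5})$. So $F$ has the boundary behaviour required in Lemma \ref{var}.

{\it Cost.} Disjoint intervals of the line $w$ are independent. Apply Proposition \ref{yy} to each interval of a finite partition $(x_j)$, and optimize the test functions. The measures $\Delta F_x$ have densities; write $b_x=\Delta_hF_x$. We obtain
$$\sum_j\int_K\mathfrak H\bigl(F_{x_{j+1}}-F_{x_j},\,b_{x_{j+1}}-b_{x_j}\bigr)dA\le2\pi I_0 .$$
In particular $b_x$ is locally in $L\log L$, so $F_x$ is continuous. Since $\mathfrak H$ is subadditive, the integrand increases under refinement. Its limit $\mathcal J(u)$ satisfies $\int_K\mathcal J\,dA\le2\pi I_0$.

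For large $x$ we have $F_{-x}<F<F_x$ on $K$. Hence $\Delta F_{-x}\le\Delta F\le\Delta F_x$, and $F$ is continuous too. On the open set where $F_x<F<F_{x'}$, subharmonicity gives $b_x\le\Delta_hF\le b_{x'}$.

At almost every point, choose such $x,x'$ with $F_{x'}-F_x\to0$, using (\ref{holder}). For each $\varepsilon>0$,
$$\varepsilon(b_{x'}-b_x)\le\mathcal J+2e^\varepsilon(F_{x'}-F_x),$$
so $b_{x'}-b_x\to0$. Subadditivity and lower semicontinuity give $\mathfrak H(|F|,\operatorname{sgn}F\cdot\Delta_hF)\le\mathcal J$. Exhausting the half-plane yields $I(F)\le I_0$.

{\it The value at $u_0$.} By Lemma \ref{reg}(a) and a union bound, $U\le|\tilde\phi|+\mathcal E_*$ near $u_0$, where $\mathcal E_*$ is a random constant and $\mathcal E_*/M\to0$. Since $\tilde\phi$ is continuous, the function $(U-\mathcal E_*-1)_+1_{\{\tilde\phi>0\}}$ is subharmonic. It is at most $\tilde\phi_+$. Since $|\phi|\le U$, it exceeds $(a-o(1))M$ somewhere within $C\delta$ of $u_\rho$. The submean inequality and continuity of $F$ give $F(u_0)\ge a$.

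Finally, $I$ is homogeneous and invariant under real affine maps. Move $u_0$ to $i$ and apply Lemma \ref{var}. Q.E.D.

\section{The scaling function on the imaginary axis}

\subsection{Deformation of the contour}

We prove Theorem \ref{main}(b). Let $v(\lambda)=\exp(-(-i\lambda/W)^p)$. Since $p\arctan0.575<\pi/2$, we have $|v|\le e^{-c(|\lambda|/W)^p}$ in the sector $|\xi|\le0.575\,y$.

Let $\chi_\pm$ be smooth functions of $\xi/y$ which increase from $0$ to $1$ across $\pm[0.572,0.575]$. Let $\theta$ increase smoothly from $0$ to $1$ across $[-1,1]$. Put
$$\chi=\chi_++(\chi_--\chi_+)\,\theta(\tilde\phi).$$
This is a smoothed version of the contour $\tilde\phi=0$, confined to the sector. Stokes' formula gives
\begin{equation}\label{stokes}
\int_0^\infty[(\cH+Q)v](iy)\,dy=2\iint(\cH+Q)\,v\,\bar\p\chi+2\iint(\chi-1_{\xi>0})\,v\,\bar\p Q .
\end{equation}
More precisely, we cut the integrals off at $|\lambda|\sim\Lambda$, take expectations, let $R\to\infty$, and then let $\Lambda\to\infty$. The boundary term is $O(e^{C\Lambda^3-c(\Lambda/W)^p})$. It vanishes because $p>3$.

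Bounded $\lambda$ contribute $O(1)$. On the annulus $|\lambda|\sim\rho$, the right side of (\ref{stokes}) is $\rho^{-1}$ times the same expression in the variable $u$. We show that this expression has expectation $O(M^{13/10+C\epsilon})\sup|v|$.

The term with $\bar\p\chi_-$ carries the factor $\theta(\tilde\phi)$. By Lemma \ref{reg}(a), $|\cH|\le C\delta^{-2}e^{2|\tilde\phi|+2\mathcal E}$. Proposition \ref{ld} and H\"older's inequality make this term exponentially small. The same holds for $\bar\p\chi_+$.

Consider the strip $|\operatorname{Re}u|\le r:=M^{-2/5+\epsilon}$. At a point of the sector outside it, (\ref{conc}) shows that $\theta(\tilde\phi)=1_{\xi>0}$ except with probability $O(M^{-\infty})$. All remaining integrands have polynomially bounded moments. So only the strip matters.

On the strip, $\p_\xi\bar\phi\asymp M$ and $\p_y\bar\phi=o(M)$, where $\xi,y$ now denote the coordinates of $u$. Hence
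$$|\nabla\tilde\phi|\le2\p_\xi\tilde\phi+CM^{-1}|\nabla\tilde\phi-\nabla\bar\phi|^2 .$$
Multiply by $\theta'(\tilde\phi)$ and integrate. Lemma \ref{reg}(b) gives $\E\iint|\nabla\chi|\le C$. Also $\nabla\chi\prec M$. By Lemma \ref{reg}(c),
$$\E\iint|\cH+Q||\nabla\chi|\le M^{C\epsilon}\bigl(M^{13/10}+r\,M\,M^{7/10}\bigr)\le M^{13/10+C\epsilon}.$$
Since $\bar\p Q=2\p\tilde\phi\,\Delta\tilde\phi$, the last integral in (\ref{stokes}) has the same bound.

Each annulus thus contributes $O(\rho^{2.9+C\epsilon})e^{-c(\rho/W)^p}$, and the sum is $O(W^{2.9+C\epsilon})$. In the variable $\lambda$, Lemma \ref{reg}(b) gives
$$\E Q(iy)=\tfrac49y^4+O(y^{8/5+C\epsilon}).$$
Together with (\ref{gal}), this proves (\ref{law}).

\subsection{Comparison with the KPZ function}\label{sec:kpz}

We use the following description from \cite[section 3]{PS} and \cite[section 3]{BR}. Let $\mathsf q(s)\sim\operatorname{Ai}(s)$ be the Hastings--McLeod solution of Painlev\'e II. Let $F_2$ be the GUE Tracy--Widom distribution function; its mean is $\mathsf m=-1.771\ldots$. Define $a_\pm(s,y)$ by
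$$\p_sa_\pm=\mathsf q\,e^{\pm(y^3/3-sy)}a_\mp,\qquad a_\pm(+\infty,y)=1,$$
and put $G=\int_{-\infty}^sa_+a_-$. For real $y$, the function $\p_s(GF_2)$ is a distribution function with mean $y^2$. Its variance is $g_{\rm KPZ}(y)$.

The value of the mean says that $G=s-y^2+\int_s^\infty(1-a_+a_-)$. Two integrations by parts give
$$g_{\rm KPZ}(y)=-y^4+2\mathsf m\,y^2+2\int s\,(F_2-1_{s>0})\,ds+2\int F_2(s)\int_s^\infty(1-a_+a_-)\,ds'\,ds .$$
The $a_\pm$ are entire in $y$. Locally uniformly in $y$, they are $1+O(e^{-cs^{3/2}})$ as $s\to+\infty$ and $O(e^{C|s|^{3/2}})$ as $s\to-\infty$. Since $F_2=O(e^{-c|s|^3})$ at $-\infty$, the formula holds for all complex $y$.

For imaginary $y$, the exponential in the differential equation has modulus one. Then $|a_\pm-1|\le\exp\int_s^\infty|\mathsf q|-1$, uniformly in $y$. Therefore
\begin{equation}\label{kpzim}
g_{\rm KPZ}(iy)=-y^4-2\mathsf m\,y^2+O(1)\qquad(y\in\mathbb R).
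\end{equation}

Suppose $g''(x)=Ag''_{\rm KPZ}(x/B)$. By analytic continuation,
$$g(iy)=-AB^{-2}y^4-2\mathsf mA\,y^2+O(1+|y|).$$
In (\ref{law}), the terms of order $W^5$ force $AB^{-2}=4/27$. The terms of order $W^3$ then force $\mathsf mA=0$. This contradiction proves Theorem \ref{main}(c).

\section{Concluding remarks}

The $SU(2)$ magnet shares the KPZ exponent but has a different scaling function. The obstruction is exact: the mean of the Tracy--Widom law appears in (\ref{kpzim}) and has no counterpart in (\ref{law}). It concerns analytic continuation and gives no lower bound on the difference at real arguments. It is therefore compatible with close numerical agreement.

The proof uses the microscopic model only through its scale and two moments. It applies unchanged to periodic circuits with several spin lengths and rapidities, provided $m_1\ne0$ in the frame where $m_0=0$.

The Hamiltonian lattice magnet and the quantum chain are expected to have the same scaling function \cite{DGIV,Tak}. We have not proved this. Such a universality theorem would carry Theorem \ref{main}(c) over to them. A closed formula for $g$ also remains unknown.

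\section*{Appendix: Proofs and details}

\subsection*{A. Proof of Lemma \ref{improve}}

Let $D^+$ be the upper half of the unit disc.

{\it Claim.} For each $\theta<1/8$ there are $\delta_0>0$ and a finite set $X\subset\mathbb Q$, containing $0$, with the following property. Suppose $U_x\ge0$ are subharmonic on $D^+$, $U_0\le y$, and for some function $F$
$$\bigl\|U_x-|F-xy^2|\bigr\|_{L^1(D^+)}\le\delta_0\qquad(x\in X).$$
Then $U_0\le4\theta^2$ on $\theta D^+$.

Suppose not, and let $X\uparrow\mathbb Q$ and $\delta_0\to0$. Along a subsequence all $U_x$ converge in $L^1_{\rm loc}$. Taking $x$ very negative shows that $F$ converges too. The limit satisfies $|F|\le y$, and every $|F-xy^2|$ is subharmonic.

For large $x$, the functions $xy^2\pm F$ are locally subharmonic. So $\Delta F$ is locally bounded and $F$ is continuous. Where $F>xy^2$ we have $\Delta F\ge2x$, and where $F<xy^2$ we have $\Delta F\le2x$. Hence $y^2\Delta F=2F$.

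For $|\xi_0|<\frac12$, the function $4y(\xi-\xi_0)^2-2y^3+3y^2$ is a supersolution. It dominates $y$ on the semicircle of radius $\frac12$ about $\xi_0$. Thus $|F|\le3y^2$ on $\frac12D^+$. Hartogs' lemma gives $U_0\le4\theta^2$ on $\theta D^+\cap\{y\ge\theta^2\}$ late in the sequence. For $y<\theta^2$ we use $U_0\le y$. This proves the claim.

Now suppose $N_\sigma(2\rho)\le K$. By (\ref{harm}), $U(\rho\lambda)\le C_1Ky$ on $D^+$. Take a line $i\ell$ with $\ell$ very small. Choose multiples $\nu_x$ of it such that $\bar\phi_{\nu_x}(\rho\lambda)$ approximates $C_1Kxy^2$. Apply the claim to
$$U_x=\frac{\log\|\Psi(\nu_x,\sigma;\rho\lambda)\|}{C_1K},\qquad F=\frac{\phi(0,\sigma;\rho\lambda)}{C_1K}.$$
By (\ref{Uphi}) and (\ref{hoef}), the $L^1$ errors have $q$-th norms at most $\delta_0/2+C(\sqrt{qK}+q)/K$. So the hypothesis fails with probability at most $Ce^{-cK}$. Fixing $\vartheta=\theta/2$ small, we obtain, for every radius $\rho$,
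$$\PP\bigl(N(\rho)\le K,\ N(\vartheta\rho)>\vartheta^{19/10}K\bigr)\le Ce^{-cK}.$$
Iteration gives
$$\PP\bigl(N(\vartheta^j\rho_1)>K\bigr)\le\PP\bigl(N(\rho_1)>\vartheta^{-19j/10}K\bigr)+Ce^{-cK},$$
which proves the lemma.

\subsection*{B. Proof of Lemma \ref{reg}}

{\it Holomorphic approximations.} Consider any pair of vertices, say $0,\mu$, and a disc $D$ of radius $r$ about $u$. Write $D_s$ for concentric discs. Assume $\|\sup_DU\|_q\le C_q\ell$ for all $q$, with $1\le\ell\le M$. Let $k=\lceil M^\epsilon\ell\rceil$, $w=ic/\rho$ and $a_\pm=\mp k[w]$. For independent uniform unit vectors $v_\pm$, put
$$\psi_\pm(\nu)=\Psi(a_\pm,\nu)v_\pm,\qquad\varphi_\pm(\nu)=\log\|\psi_\pm(\nu)\|,\qquad\nu=0,\mu .$$
These four functions $\varphi$ are subharmonic. Let $\mathfrak m$ be the sum of their Riesz measures.

Expand $v_+=c_+n_+(a_+)+c_-n_-(a_+)$. At each point, outside an event of probability $O(M^{-\infty})$, we have $\pm\phi_\pm(a_+,\nu)\ge ck$, and $|\log|c_\pm||$ is a small multiple of $k$. Then, up to $e^{-ck}$, the direction of $\psi_+(\nu)$ is $n_+(\nu)$ and
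$$\varphi_+(\nu)=\phi_+(a_+,\nu)+\log|c_+| .$$
Here $\E\log|c_+|=0$. The same holds for $\psi_-$. When $\ell=M$, the exceptional probability is at most $e^{-ck}$, by Proposition \ref{rigid}.

Hence $\varphi_\pm(\mu)-\varphi_\pm(0)$ differs from $\phi_\pm$ by $O(M^{-\infty})$ in every $L^q$. Denote the resulting approximation of $\phi$ by $\phi^k$. The means of the $\varphi$ are, to the same accuracy, smooth functions with Laplacian $O(k)$. Therefore
$$\E\,\mathfrak m(D_s)\le Cks^2\qquad(\delta\le s\le r/4).\eqno({\rm B1})$$

{\it Higher moments.} Follow $v_+$ along the $2k$ edges from $a_+$ to $a_-$, at two points $u',u''\in D_{3s}$. Let $d_j\le1$ be the chordal distance between the two directions after $j$ steps. Since $\E\|L_wn\|^{-2}<1$, we have $\E(d_{j+1}\mid\text{past})\le\kappa d_j+Cs$ with $\kappa<1$.

For suitable small $c,c'>0$, the process $\exp(c\sum_{i<j}d_i+c'd_j-Cjs)$ is therefore a supermartingale. The two increments of $\varphi_+$ differ by at most $C(d_j+s)$. So
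$$\E\exp\bigl(c\,|\varphi_+(a_-;u')-\varphi_+(a_-;u'')|\bigr)\le e^{Cks}.$$
Let $\alpha^k$ be the angle term formed with $\psi_\pm$. Constancy of $\psi_+\wedge\psi_-$ gives
$$\varphi_+(\nu)+\varphi_-(\nu)=\varphi_+(a_-)+\alpha^k(\nu)-\alpha^k(a_-).$$
The $\alpha^k$ have bounded moments. If $\ell=M$, they have a bounded exponential moment. Comparing averages over concentric discs by Jensen's formula, we find
$$\|\mathfrak m(D_s)\|_q\le C_q(1+ks).\eqno({\rm B2})$$
If $\ell=M$, we may take $C_q=Cq$. Comparison with the radius $1/k$ then also gives $\|\mathfrak m(D_s)\|_q\le Cq/\log M$ for $s\le M^{-\epsilon/2}/k$.

{\it Part {\rm(a)}.} Take $\ell=M$ and $r\asymp1$. The Riesz representation gives
$$\avg_{D_{C\delta}}|\nabla\varphi|\le C\sum_{s\ge\delta\text{ dyadic}}\frac{\mathfrak m(D_s)}s+C\|\varphi\|_{L^1(D)}.\eqno({\rm B3})$$
Thus $\delta\avg|\nabla\phi^k|$ has $q$-th norm at most $Cq/\log M$. The errors $\phi-\phi^k$ are bounded by $2U$, and $e^{-ck}$ beats the exponential moments of $U$. It follows that
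$$\E\exp\bigl(q\avg_{D_{C\delta}}|\phi-\tilde\phi(u)|\bigr)\le C_q\qquad\text{for all }q .$$
This gives $\nabla\tilde\phi\prec M$ and the bound on the oscillation of $\tilde\phi$. The bound on $U$ follows from subharmonicity, (\ref{Uphi}) and Lemma \ref{angles}.

{\it Part {\rm(b)}.} For $r\asymp1$, (B1) and (B2) give $\E\,\mathfrak m(D_s)^2\le M^{C\epsilon}k^2s^2$. By (B3), $\E|\nabla\tilde\phi_\pm|^2\le M^{C\epsilon}\ell^2$.

Split $\mu$ at a vertex $\nu_{R'}$ with $R'=\rho^{8/5}$. By (\ref{rem}), the preceding bound applies to the remainder with $\ell=M^{3/5}$. The vertex $\nu_{R'}$ is a difference of two increasing paths. Cut each into $O(M^{6/5})$ blocks of mass at most $\rho^{-2}$. The bound applies to each block with $\ell=1$. The centred contributions of the blocks are martingale differences, forwards for $\phi_+$ and backwards for $\phi_-$. Their variances add, which proves (b).

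{\it Part {\rm(c)}.} Take $r=M^{-3/10}$ and $\ell=M^{7/10}$. The hypothesis on $U$ follows from (\ref{conc}), (\ref{Uphi}) and subharmonicity. The bound on $\Delta\tilde\phi$ follows from (B1).

Let $n'_\pm$ be the spherical derivatives of the directions of $\psi_\pm$, and put $e(\nu)=e^{\alpha^k(\nu)}(|n_+'|+|n_-'|)$. At a given point, normalize the $\psi_\pm(\nu)$ holomorphically to unit vectors which are orthogonal to their derivatives. Let $E_\nu$ be the resulting frames. Then $\Psi E_0=E_\mu\mathsf D$ with $\mathsf D$ diagonal, and
$$E_\mu^{-1}\Psi'\Psi^{-1}E_\mu=\mathsf D'\mathsf D^{-1}+E_\mu^{-1}E_\mu'-\mathsf DE_0^{-1}E_0'\mathsf D^{-1}.$$
The entries of $\mathsf D$ have ratio of modulus $e^{2\phi^k}$, and their logarithmic derivatives differ by $4\p\phi^k$. Also $\|E_\nu^{-1}E_\nu'\|\le Ce(\nu)$. With $e=e(0)+e(\mu)$, the determinant gives
$$|\cH+(2\p\phi^k)^2|\le Ce^{2|\phi^k|}\bigl(|\nabla\phi^k|\,e+e^2\bigr).\eqno({\rm B4})$$

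Along an increasing path, $|n_{j+1}'|\le\|L_wn_j\|^{-2}|n_j'|+C$. Moreover $\E\|L_wn\|^{-2b}<1$ for $0<b<2$. Since the opposite direction is independent and uniform, $\|e(0)\|_b\le C_b$ for $b<2$. The same bound holds for the translate $\hat e(\mu)$, formed with $\Psi(\mu+a_\pm,\mu)v_\pm$.

The two pairs of direction fields at $\mu$ are holomorphic and $O(M^{-\infty})$-close in mean. They have polynomially bounded expected Dirichlet energy. Partition the disc into squares of side $M^{-n}$, with $n$ large. On all but polynomially many squares, independently of $n$, both fields have small energy and Cauchy's estimate applies. So their derivatives are also $O(M^{-\infty})$-close in mean. As $\log^+e(\mu)$ has polynomially bounded moments, we may replace $e(\mu)$ by $C(1+\hat e(\mu))$ in geometric means over $D_\delta$, outside an event of probability $O(M^{-\infty})$.

Apply the submean inequality to $\log|\cH+Q(u)|$ on $D_\delta$, and use (B4). On $\{|\tilde\phi(u)|\le1\}$, up to a factor $\prec1$,
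$$|\cH+Q|(u)\le MY+Y^2,\qquad Y=1+\bar e+\avg_{D_\delta}|\nabla\phi^k-\nabla\tilde\phi(u)|,$$
where $\bar e=\avg_{D_\delta}(e(0)+\hat e(\mu))$.

By the Riesz representation, the last term of $Y$ is at most $Y_1+Y_2$. Here $Y_2\prec\delta k/r^2\prec M^{3/10}$ comes from the harmonic part and the variation of the smoothing radius, and
$$Y_1=C\int_{D_{r/4}}\frac{\delta\,\mathfrak m(du')}{(\delta+|u-u'|)^2}.$$
By (B1) and (B2), $\E Y_1\le Ck\delta\log M$ and $Y_1\prec M$. Hence, up to a factor $\prec1$,
$$MY+Y^2\le M^{13/10}+M^{7/10}\bar e^2+MY_1 .$$
By (a), $|\cH+Q|1_{\{|\tilde\phi|\le1\}}$ has polynomially bounded moments. It can therefore be truncated at a fixed power $M^{C'}$ with negligible error. Finally, $\E\min(\bar e^2,M^{C'})\le M^\epsilon$ for large $M$, because $\bar e$ is bounded in every $L^b$ with $b<2$. This proves (c).

\subsection*{C. Proof of Lemma \ref{var}}

Let $d$ be the hyperbolic distance from $i$, and put $s=\sinh d$, $c=\cosh d$. Then
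$$4y^2s^2=(y^2-1)^2+2(1+y^2)\xi^2+\xi^4 .$$
Define
$$\eta_+=\log(1+s^{-2}),\qquad\eta_-=2\log\frac{\sinh\vartheta}\vartheta\quad\text{with }\sinh\vartheta=1/s .$$
Away from $i$, they satisfy $\Delta_h\eta_+=2(1-e^{-\eta_+})$ and $\Delta_h\eta_-=2(e^{\eta_-}-1)$. Put $N_+(\eta)=e^{-\eta}-1+\eta$ and $N_-(\eta)=e^\eta-1-\eta$. Let $\mathcal N=N_+$ where $F\ge0$, and $\mathcal N=-N_-$ where $F<0$.

{\it A test function.} By the method of sub- and supersolutions, there is $\eta$ with $\eta_-\le\eta\le\eta_+$ and
$$\Delta_h\eta=2\eta-2\mathcal N(\eta)-4\pi\delta_i .$$
The coefficient of $\delta_i$ is fixed by $\eta_\pm\sim-2\log d$. Choosing $\varepsilon=-\eta\operatorname{sgn}F$ in $\mathfrak H$ gives
$$I(F)\ge\frac1{2\pi}\int\bigl[-\eta\Delta_hF+2F(\eta-\mathcal N)\bigr]dA .$$
Apply Green's formula to $F-\bar F$, with smooth cutoffs. Away from $i$ we have $\eta+y|\nabla\eta|\le Cy^2/|u+i|^4$. So the assumptions on $F$ make the boundary terms vanish. The result is
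$$I(F)\ge2F(i)-\mathcal V,\qquad\mathcal V=-2x_0+\frac1\pi\iint(\xi-x_0)\,\mathcal N\,d\xi\,dy .$$
For $\mathcal N=-N_-$ and $\eta=\eta_-$, Green's formula with $\cosh d$ gives $\int N_-(\eta_-)\,d(s^2)=1$. In that case $\mathcal V=-x_0$.

{\it Reduction to $\eta_-$.} Put $Y=1+y^2$ and
$$f=1.3\,Y^{-1/2},\qquad a=f-x_0,\qquad\varrho=-\tfrac12y^2(f''+4f'/y)=0.65\,y^2(2Y+3)Y^{-5/2}.$$
Green's formula with $y^2f$ gives
$$\mathcal V=2a(1)+\frac1\pi\iint\bigl[(\xi+a)\mathcal N-\varrho\eta\bigr]d\xi\,dy .$$
The integrand is at most the convex function
$$\Phi(\eta)=(\xi+a)_+N_+(\eta)+(\xi+a)_-N_-(\eta)-\varrho\eta .$$
We claim that $\Phi(\eta_+)\le\Phi(\eta_-)$.

The power series of $\sinh\vartheta/\vartheta$ gives
$$e^{\eta_-/2}\le\tfrac13(2+\coth d),\qquad\text{hence}\quad e^{\eta_-}\le1+\frac1{3s^2}.\eqno({\rm C1})$$
By convexity of the exponential, the chord slopes of $N_-$ and $N_+$ on $[\eta_-,\eta_+]$ are at most $2/(3s^2)$ and $1/(1+\frac32s^2)$, respectively.

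Put $K=\frac{3.9}{16}(2Y+3)Y^{-5/2}$. Completing a square gives
$$\tfrac32s^2\varrho-|\xi|\ge b:=K(Y-2)^2-\frac1{8KY}.$$
The claim therefore follows from $b+f\ge x_0$ and $b+\varrho-f\ge-x_0$. These are elementary inequalities in the single variable $Y\ge1$:
$$b+f=\frac1{\sqrt Y}\Bigl[\frac{39Y}{80}+\frac{13}{10}\Bigl(\frac14-\frac3{2Y}\Bigr)^2-\frac{20Y^2}{39(2Y+3)}\Bigr]>0.59,$$
$$b+\varrho-f=b+f-\frac{0.65}{\sqrt Y}\Bigl(2-\frac1Y+\frac3{Y^2}\Bigr)>-0.4 .$$
The two minima are about $0.594$ and $-0.38$, attained near $Y=3.1$ and $Y=1.5$.

Thus $\Phi(\eta)\le\Phi(\eta_-)$. Subtracting the identity for $\eta_-$, we obtain
$$\mathcal V+x_0\le\frac1\pi\iint(\xi+a)_+\,\kappa\,d\xi\,dy,\qquad\kappa=N_+(\eta_-)+N_-(\eta_-).\eqno({\rm C2})$$

{\it The last integral.} Parametrize a hyperbolic circle by $\xi=s\cos t$, $y=c+s\sin t$. Let $\langle\cdot\rangle$ be the mean with weight $y\,dt/(2\pi c)$. Then $d\xi\,dy/\pi$ is $d(s^2)$ times this mean, and $\langle\xi^2\rangle=s^2/2$.

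Both $y^2f$ and $y^2f^2$ are supersolutions of $\Delta_h-2$. So $\langle f\rangle\le f(1)$ and $\langle f^2\rangle\le f(1)^2=0.845$. The inequality $X_+\le(X+x_0c)^2/(4x_0c)$ then gives
$$4x_0\langle(\xi+a)_+\rangle\le\frac{(a(1)+x_0c)^2+s^2/2}c\le0.845+\frac56\,\frac{s^2}c .$$
By (C1) and an integration by parts,
$$\int\kappa\,d(s^2)\le1+\int_1^\infty\frac{2(X+5)\,dX}{(X+1)(X+2)^3}=8\log\tfrac32-2<\tfrac54 .$$
Also $\kappa\le4e^{-2d}/(9s^2)$, so $\int(s^2/c)\,\kappa\,d(s^2)\le8/27$. Inserting these bounds in (C2) yields
$$4x_0(\mathcal V+x_0)\le0.845\cdot\tfrac54+\tfrac56\cdot\tfrac8{27}<1.304 .$$
Since $4x_0^2>1.3087$, we get $\mathcal V<-0.002$. Q.E.D.

\end{document}
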